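\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defi}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\lr}[1]{\langle #1\rangle}
\newcommand{\ga}{\gamma}
\newcommand{\al}{\alpha}
\newcommand{\ka}{\kappa}
\newcommand{\ls}{\lesssim}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\step}[1]{\smallskip\noindent\underline{\it #1}}

\begin{document}

\title[Optimal smoothing for the non-cutoff Boltzmann equation]{Optimal smoothing estimates for the non-cutoff soft potential Boltzmann equation with polynomially decaying data}
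\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how much regularity the non-cutoff Boltzmann equation on the torus produces from finitely many velocity moments, for soft potentials $-1-2s<\ga<0$. One derivative costs exactly $\ka=\min\{|\ga|/(2s),(|\ga|-s)^+/s\}$ powers of the velocity weight. If $\ga+s\ge0$, strong solutions with ten moments in $L^2$ become $H^\infty$ in $(x,v)$. If $\ga+s<0$, typical data with $\ell$ moments gain no more than $\ell/\ka$ derivatives. In this case there are also $C^\infty$ data near equilibrium, with polynomial decay of arbitrarily high order, whose global solutions fail to be $C^\infty$ at bounded velocities. Hence the smoothing conjecture stated by He and Ji is true for $\ga+s\ge0$, once the order of decay exceeds a fixed number, and is false for $\ga+s<0$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

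\section{Introduction}

We study the Boltzmann equation
\begin{equation}\label{B}
\cT f:=\partial_tf+v\cdot\nabla_xf=Q(f,f)
\end{equation}
for a density $f(t,x,v)\ge0$, with $x\in\T^3=\R^3/\mathbb Z^3$ and $v\in\R^3$. Without angular cutoff, $Q$ is a fractional diffusion in $v$ as long as the macroscopic quantities obey
\begin{equation}\label{hydro}
0<m_0\le\rho(t,x):=\int f\,dv\le M_0,\qquad \int f|v|^2dv\le E_0,\qquad\int f\ln f\,dv\le H_0 .
\end{equation}
Two methods turn this diffusion into smoothness.

\noindent\underline{(i).} {\it Energy estimates.} Solutions with some Sobolev regularity, positive density and all moments are $H^\infty$ at positive times \cite{AMUXY,CH}.

\noindent\underline{(ii).} {\it De Giorgi and Schauder estimates.} For $\ga+2s\in[0,2]$, Imbert and Silvestre \cite{IS} bound all derivatives under \eqref{hydro}. Henderson, Snelson and Tarfulea \cite{HST} construct classical solutions from bounded data for all $-3<\ga<0$.

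For soft potentials both methods spend some decay in $v$ on every derivative, so they reach $C^\infty$ only for data decaying faster than any polynomial. We find the exact amount that has to be spent.

\subsection{Collision kernel, weak solution and strong solution}
The collision operator is
\[
Q(g,h)=\int_{\R^3}\int_{\Sp}B\,(g_*'h'-g_*h)\,d\sigma dv_*,\qquad v',v_*'=\frac{v+v_*}2\pm\frac{|v-v_*|}2\sigma,
\]
where $h'=h(v')$, $g_*=g(v_*)$, and so on. With $\cos\theta=\sigma\cdot(v-v_*)/|v-v_*|$, we keep the hypotheses of \cite{HJ}:
\begin{itemize}
\item[\bf(A1)] $B=|v-v_*|^\ga b(\cos\theta)$, and $b=0$ for $\theta>\pi/2$;
\item[\bf(A2)] $\sin\theta\,b(\cos\theta)\sim\theta^{-1-2s}$ on $(0,\pi/2]$, where $0<s<1$;
\item[\bf(A3)] $-1-2s<\ga<0$.
\end{itemize}
They cover all soft inverse power laws, for which $\ga=\frac{p-5}{p-1}$ and $s=\frac1{p-1}$ with $2<p<5$.

\begin{defi}
A nonnegative $f\in L^2([0,T]\times\T^3;L^2_5)$ is a \emph{weak solution} with datum $f_0$ if, for all $t\in[0,T]$ and all smooth $\phi$ with compact support in $v$,
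\begin{equation}\label{weak}
\int f(t)\phi(t)\,dxdv-\int f_0\phi(0)\,dxdv=\int_0^t\!\!\int\big(f\,\cT\phi+Q(f,f)\phi\big)\,dxdvdt'.
\end{equation}
The last term is given by \eqref{rep} below. We call $f$ a \emph{strong solution of order $\ell$} if moreover
\[
f\in L^\infty([0,T];H^2_xL^2_\ell)\cap L^2([0,T];H^2_xH^s_{\ell+\ga/2}),\qquad\inf\rho>0 .
\]
\end{defi}

\subsection{Basic notation and function spaces}
We write $\lr v=(1+|v|^2)^{1/2}$, $a^+=\max\{a,0\}$ and $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$. The relation $a\ls b$ means $a\le Cb$, and $a\sim b$ means $a\ls b\ls a$. The spaces $L^p_\ell$, $H^n_\ell$, $W^{n,\infty}_\ell$ consist of the functions $h(v)$ with $\lr v^\ell h$ in $L^p$, $H^n$, $W^{n,\infty}$. We abbreviate $\|\cdot\|_{L^p}$ to $\|\cdot\|_p$, and $(\cdot,\cdot)$ is the $L^2$ product. For functions of $(x,v)$, the spaces $\cH^n_\ell$ and $\cW^n_\ell$ are defined by $\lr v^\ell f\in H^n(\T^3\times\R^3)$ and $\lr v^\ell f\in W^{n,\infty}(\T^3\times\R^3)$. For $z=(y,w)\in\R^6$ we put $\tau_zf=f(x+y,v+w)$ and $\Delta_z=\tau_z-1$. The operators $\tau_w,\Delta_w$ act on $v$ alone.

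\subsection{Purpose and related topics}
He and Ji \cite{HJ}, referring also to \cite{IS2}, stated the following problem.

\smallskip
\noindent{\bf Conjecture.} {\it For soft potentials, a solution of \eqref{B} satisfying \eqref{hydro} is $C^\infty$ in $(x,v)$ at positive times, even when its datum decays only polynomially in $v$.}
\smallskip

Their main result \cite[Theorem 1.1]{HJ} concerns $\ga+2s<0$. It gives data in $L^\infty_xL^2_\ell$ whose weak solutions in $L^\infty_tL^\infty_xL^2_\ell$ never enter $H^{n_1}_xH^{n_2}_v$ when $n_1+n_2>2s\ell/|\ga+2s|$. This obstruction lives at $|v|=\infty$ and does not decide the conjecture. In the positive direction, \cite[Proposition 1.3]{HJ} gives strong solutions a finite number of derivatives, proportional to $\ell$ but with a smaller constant. Later work on homogeneous equations includes \cite{HJL}, for the Landau--Coulomb equation, and \cite{DGJ}, for inverse power laws with $\ga+2s<0$. The latter proves smoothing at the price of $|\ga|/(2s)$ moments per derivative. To our knowledge the conjecture had not been decided for any $\ga<0$.

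\subsection{Informal analysis and typical data}
This paragraph is heuristic. A particle of speed $R\gg1$ is deflected by an angle of order $\al$ at the rate $R^\ga\al^{-2s}$. Along its direction of motion, its velocity then changes by $R\al^2+O(\al)$. An oscillation of frequency $m$ in that direction is therefore damped at the rate $R^\ga(Rm+m^2)^s$. It survives for a unit time when $m\ls R^\ka$, where
\begin{equation}\label{kappa}
\ka:=\begin{cases}0,&-s\le\ga<0,\\ |\ga+s|/s,&-2s<\ga<-s,\\ |\ga|/(2s),&\ga\le-2s.\end{cases}
\end{equation}

Suppose $\ka>0$. Fix a nonzero $\chi\in C_c^\infty(-1,1)$ with $0\le\chi\le1$. For $0<\beta<\ka$ and integers $R\ge100$, set
\begin{equation}\label{packet}
m=2\pi\lceil R^\beta\rceil,\quad\varrho=\sqrt{R/m},\quad V=R\varrho^2,\quad
\chi_R(v)=\chi\Big(\frac{10(v_1-R)}R\Big)\chi\Big(\frac{v_2}\varrho\Big)\chi\Big(\frac{v_3}\varrho\Big).
\end{equation}
For $\iota\in\{0,1\}$, the wave packet $\phi_R^\iota(t)=\chi_R(v)\exp\big(imv_1-i\iota m(x_1-tv_1)\big)$ satisfies $\cT\phi_R^\iota=0$.

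\begin{defi}
A datum $f_0$ is \emph{$(\ell,\iota)$-typical} if, for all rational $\beta\in(0,\ka)$ and $\epsilon>0$,
\begin{equation}\label{typical}
\sup_R\,R^{\ell+\epsilon}V^{-1/2}\Big|\int f_0\,\phi_R^\iota(0)\,dxdv\Big|=+\infty .
\end{equation}
\end{defi}

\subsection{Main results}
The first theorem says that $\ka$ moments per derivative suffice.

\begin{thm}[Gain of Sobolev regularity]\label{T1}
Let $f$ be a strong solution of order $\ell\ge10$, and let $n\ge0$ satisfy $\ka n\le\ell-10$. Then, for every $t_1\in(0,T)$,
\[
\sup_{t_1\le t\le T}\|f(t)\|_{\cH^n_{\ell-1-\ka n}}\le C .
\]
Here $C$ depends only on $B,n,\ell,t_1,T$, $\inf\rho$ and the norms that define a strong solution. If $f_0\in\cH^{n+1}_\ell$, one may take $t_1=0$, and $C$ then depends on this norm too. In particular, if $\ga+s\ge0$, then $f(t)\in\cH^n_{\ell-1}$ for all $n$ and all $t>0$.
\end{thm}

The second theorem says that they are needed.

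\begin{thm}[Finite smoothing effect]\label{T2}
Suppose $\ga+s<0$ and $\ell\ge5$.
\begin{itemize}
\item[(i)] The $(\ell,1)$-typical data form a dense $G_\delta$ in the cone of nonnegative functions of $L^\infty_xL^2_\ell$. The $(\ell,0)$-typical data do so in the corresponding cone of $H^2_xL^2_\ell$.
\item[(ii)] Let $f\in L^2([0,T]\times\T^3;L^2_\ell)$ be a weak solution with $(\ell,\iota)$-typical datum. If $n_1,n_2,\ell'\in\R$ and $\ell'+\ka(\iota n_1+n_2)>\ell$, then $\|f(t)\|_{H^{n_1}_xH^{n_2}_{\ell'}}=+\infty$ for all $t\in[0,T]$.
\end{itemize}
\end{thm}

The third theorem moves the obstruction to bounded velocities. Let $\cX$ be the set of nonnegative $f_0\in C^\infty(\T^3\times\R^3)\cap\cH^8_\ell$ that have the total mass, momentum and energy of $\mu$ and satisfy $\|f_0-\mu\|_{\cH^8_\ell}\le\epsilon_1$. We give it the complete metrizable topology of convergence in $\cH^8_\ell$ and in $C^\infty_{\rm loc}$.

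\begin{thm}[Loss of local smoothness]\label{T3}
Suppose $\ga+s<0$. There are $\epsilon_1,r_0>0$, depending only on $B$, such that the following holds for $\ell\ge48+10\ka$. Every $f_0\in\cX$ generates a global strong solution $f$ satisfying \eqref{hydro}, and $f(t)\in C^k$ for all $t>0$ and all integers $k\le(\ell-18)/\ka-4$. For $f_0$ in a dense $G_\delta$ subset of $\cX$, there is a dense $G_\delta$ set of times $t>0$ at which
\[
f(t)\notin C^k(U\times B_{3r_0})\qquad\text{for all nonempty open }U\subset\T^3\text{ and all integers }k\ge10+(\ell+1)/\ka .
\]
\end{thm}

Together with the results quoted in the Appendix, these theorems answer the conjecture.

\begin{cor}\label{C1}
If $\ga+s<0$, the conjecture is false, however large the order of polynomial decay is. If $-s\le\ga<0$, there is $q_0=q_0(B)$ with the following properties.
\begin{itemize}
\item[(i)] For a solution in the sense of \cite{IS} satisfying \eqref{hydro}, and for all $n$ and $t_1>0$, the quantity $\sup_{t\ge t_1}\|f(t)\|_{\cH^n_9}$ is bounded in terms of $B,n,t_1$, the constants in \eqref{hydro} and the single norm $\|f_0\|_{\cW^0_{q_0}}$.
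\item[(ii)] A periodic solution given by \cite[Theorem 1.1]{HST}, with $f_0\in\cW^0_{q_0}$ and satisfying \eqref{hydro}, is $C^\infty$ in $(x,v)$ for $t>0$.
\end{itemize}
\end{cor}

\noindent$\bullet$ {\it Comment on the exponents.} For $\ga+2s<0$, Theorem \ref{T2} lowers the index $2s\ell/|\ga+2s|$ of \cite{HJ} to $2s\ell/|\ga|$. It also adds the range $-2s\le\ga<-s$, and it drops the hypothesis that the solution be bounded in $(t,x)$. It asks for $\ell\ge5$, where \cite{HJ} asks for $\ell\ge3$. By Theorem \ref{T1}, neither $\ka$ nor the range $\ga+s<0$ can be improved.

The two theorems do apply to the same solutions. The $(\ell,0)$-typical property is preserved by averaging in $x$, by multiplication by a positive constant, and by adding $\mu$ or a compactly supported function. So for $\ell\ge48$ there are homogeneous typical data as in Lemma \ref{LCHJ}, and their solutions are strong of order $\ell$. For inverse power laws, the conjecture holds when $4\le p<5$ and fails when $2<p<4$. In particular, the rapid decay assumed in \cite{IS} cannot be replaced by decay of finite order when $3\le p<4$.

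\smallskip
\noindent$\bullet$ {\it Comment on what is not proved.} We do not find the least order of decay that gives smoothness when $\ga+s\ge0$. We do not know whether the singular times in Theorem \ref{T3} fill $(0,\infty)$. Kernels with $\ga+2s\le-1$ are not treated.

\smallskip
\noindent$\bullet$ {\it Comment on the method.} The anisotropy of $Q$ is described in \cite{AMUXY2,GS,He}. The upper bound in \cite[Theorem 1.4]{He} already contains a term of order $s$ with weight $\lr v^{\ga+s}$. He and Ji \cite{HJ} pointed out the operator $(v\cdot\nabla_v)^s$, and the condition $\ga+s<0$ for radial homogeneous solutions. The new step for Theorem \ref{T1} is a norm that controls $Q$ from both sides with no gap in the weight, including this dilation part.

The transfer of regularity to $x$ is Bouchut's principle \cite{Bo}, which we prove directly in that norm. A bootstrap on increments is also used in \cite{IS}. Our $L^1$ stability estimate is a variant of that of Desvillettes and Mouhot \cite{DM}. In Theorem \ref{T3}, fast packets of Knapp type refocus at a chosen time, as in plasma echoes or in dispersive blow-up \cite{BS}, and collisions pass their oscillation to the slow particles.

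\subsection{Organization of the paper}
Section 2 contains the estimates for $Q$ and the hypo-elliptic estimate. Theorems \ref{T1}, \ref{T2} and \ref{T3} are proved in Sections 3, 4 and 5. The Appendix states the results that we quote.

\section{Estimates of the collision operator and a hypo-elliptic estimate}

\subsection{The model operator}
Write $u=v_*$ and $\al=\theta/2\in(0,\pi/4]$. For fixed $u,v,\al$, the velocity $v'$ runs over the circle
\[
|v'-u|=|v-u|\cos\al,\qquad|v'-v|=|v-u|\sin\al .
\]
All points $\tilde v$ of the segment $[v,v']$ satisfy $|v-u|/\sqrt2\le|\tilde v-u|\le|v-u|$. Let $P_{\al,u}\phi(v)$ be the mean of $\phi$ over this circle. Put $d\nu(\al)=2\pi b(\cos\theta)\sin\theta\,d\theta\sim\al^{-1-2s}d\al$ and
\[
A_u\phi=\int(P_{\al,u}\phi-\phi)\,d\nu(\al),\qquad k_h(u)=A_u^*\big(|\cdot-u|^\ga h\big).
\]
The pre-post collisional change of variables gives
\begin{equation}\label{rep}
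(Q(g,h),\phi)=\int g(u)\,\big(|\cdot-u|^\ga h,A_u\phi\big)\,du,\qquad\text{that is,}\qquad Q(g,h)=\int g(u)k_h(u)\,du .
\end{equation}
The mean of $v'-v$ is $-(v-u)\sin^2\al$. Hence
\begin{equation}\label{taylor}
|P_{\al,u}\phi-\phi|(v)\ls\al^2\Big(|v-u||\nabla\phi(v)|+|v-u|^2\sup_{v'}\sup_{[v,v']}|\nabla^2\phi|\Big).
\end{equation}
So \eqref{rep} converges absolutely for $g,h\in L^2_5$ and $\phi\in C_c^2$, and it is the limit of its angular cutoff versions.

Let $M_\al$ be the mean over circles of angular radius $\al$ on spheres centred at the origin. It is a contraction on every $L^p$ and is symmetric on $L^2$. We have
\[
P_{\al,u}\phi(v)=[M_\al\phi(u+\cdot)]\big((v-u)\cos\al\big)=[M_{\pi/2-\al}\phi(v+\cdot)]\big((u-v)\sin\al\big).
\]
This yields the regular and singular changes of variables:
\begin{equation}\label{cv}
\|P_{\al,u}\phi\|_p\le(\cos\al)^{-3/p}\|\phi\|_p,\qquad\|P_{\al,u}\phi(v)\|_{L^2_u}\le(\sin\al)^{-3/2}\|\phi\|_2 .
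\end{equation}
The first is an equality if $p=1$ and $\phi\ge0$.

Set $\Omega_0=(v-u)\cdot\nabla$ and $\Omega_j=((v-u)\wedge\nabla)_j$ for $j=1,2,3$. These fields commute with $A_u$ and $A_u^*$, and
\begin{equation}\label{fields}
|v-u|^2|\nabla\phi|^2=\sum_{j=0}^3|\Omega_j\phi|^2 .
\end{equation}
Put $\Delta_{\Sp}=\sum_{j=1}^3\Omega_j^2$ and $[\phi]_u=|\phi|+|\Omega_0\phi|+|\Delta_{\Sp}\phi|$. For $u=0$, Green's formula on spherical caps reads
\begin{equation}\label{green}
M_\al\phi-\phi=\int_0^\al\frac1{\sin\vartheta}\int_0^\vartheta\sin\vartheta'\,M_{\vartheta'}\Delta_{\Sp}\phi\,d\vartheta'd\vartheta .
\end{equation}
Both $P_{\al,0}$ and $P^*_{\al,0}$ are $M_\al$ composed with a dilation, with ratio and prefactor $1+O(\al^2)$. By \eqref{green} and integration along rays,
\begin{equation}\label{second}
|P_{\al,u}\phi-\phi|+|P^*_{\al,u}\phi-\phi|\ls\al^2\mathcal M_\al[\phi]_u .
\end{equation}
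Here $\mathcal M_\al$ is a positive operator, uniformly bounded on all $L^p$, which averages over points $\tilde v$ with $|\tilde v-v|\ls\al|\tilde v-u|$. We use \eqref{second} for $\al^2\le\|\phi\|_p/\|[\phi]_u\|_p$ and the $L^p$ bounds of $P_{\al,u},P^*_{\al,u}$ for larger $\al$. This gives
\begin{equation}\label{Lp}
\|A_u\phi\|_p+\|A_u^*\phi\|_p\ls\|\phi\|_p^{1-s}\|[\phi]_u\|_p^s,\qquad1\le p\le\infty .
\end{equation}

Next define
\[
E_u(H)=\int_{\R^3}\int_{\Sp}b\,|H(v')-H(v)|^2d\sigma dv,\qquad N_u(H)^2=\|H\|_2^2+E_u(H).
\]
Since $|\psi(v')-\psi(v)|\ls\al\sup|\cdot-u||\nabla\psi|$, we have
\begin{equation}\label{mult}
N_u(\psi H)\ls\sup\big(|\psi|+|v-u||\nabla\psi|\big)\,N_u(H).
\end{equation}
Let $S=-i(\Omega_0+\frac32)$ be the self-adjoint generator of dilations about $u$, and let $\Lambda_u=1-\Delta_{\Sp}+|S|$.

\begin{lem}\label{Lmodel}
For all $u,u'\in\R^3$,
\begin{gather}
N_u(H)\sim\|\Lambda_u^{s/2}H\|_2,\qquad|(A_uH,G)|\ls N_u(H)N_u(G),\label{sector}\\
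N_u(H)\ls N_{u'}(H)+|u-u'|^s\|H\|_{H^s}.\label{centre}
\end{gather}
\end{lem}

\begin{proof}
\step{Step 1: Proof of \eqref{sector}.} Expand in spherical harmonics of degree $l$ about $u$, and take the Mellin transform in the radius, with dual variable $\xi$. Then $\Lambda_u$ becomes multiplication by $\lambda=1+l(l+1)+|\xi|$, and $P_{\al,u}$ becomes multiplication by
\[
(\cos\al)^{-3/2+i\xi}\,p_l(\cos\al),
\]
where $p_l$ is the Legendre polynomial. By \eqref{green}, this number differs from $1$ by $O(\min\{1,\al^2\lambda\})$. So the symbol of $A_u$ is $O(\lambda^s)$.

By \eqref{cv}, $E_u(H)=-2\operatorname{Re}(A_uH,H)+c\|H\|_2^2$ for a constant $c$. Thus $E_u$ has the symbol
\[
2\int(1-XY)\,d\nu(\al)+O(1),\qquad X=p_l(\cos\al),\quad Y=\cos(\xi\ln\cos\al).
\]
The integrand is nonnegative. If $\al^2\lambda\le1/2$, then $X,Y\in[\frac12,1]$. In that case \eqref{green} gives $1-X\gtrsim l(l+1)\al^2$, and clearly $1-Y\gtrsim\xi^2\al^4$. Since $1-XY\ge\max\{1-X,1-Y\}$, the integral is
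\[
\gtrsim l(l+1)\lambda^{s-1}+\xi^2\lambda^{s-2}\gtrsim\lambda^s-C .
\]
As $E_u\ge0$, both claims in \eqref{sector} follow.

\step{Step 2: Proof of \eqref{centre}.} On harmonics of degree $l\ge1$ we have $(l(l+1))^{s-1}|\Omega_j|^2\le|\Omega_j|^{2s}\le(l(l+1))^s$. Hence $\Lambda_u^s\sim1+\sum_{j=1}^3|\Omega_j|^{2s}+|S|^s$ as quadratic forms. By the spectral theorem,
\[
N_u(H)^2\sim\|H\|_2^2+\sum_{j=1}^3\int_0^1\|e^{t\Omega_j}H-H\|_2^2\frac{dt}{t^{1+2s}}+\int_0^1\|e^{itS}H-H\|_2^2\frac{dt}{t^{1+s}} .
\]
Moving the centre from $u'$ to $u$ composes each of these unitary operators with a translation $\tau_{w(t)}$, where $|w(t)|\ls t|u-u'|$. By Plancherel's theorem, $\int_0^1\|\Delta_{w(t)}H\|_2^2\,t^{-1-2s}dt\ls|u-u'|^{2s}\|H\|_{H^s}^2$. This proves \eqref{centre}.
\end{proof}

\subsection{The dissipation space}
Let $\cD$ be the completion of $C_c^\infty(\R^3)$ for the norm
\[
\|h\|_\cD^2=\|h\|_2^2+\|H\|_{H^s}^2+E_0(H),\qquad H=\lr v^{\ga/2}h .
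\]
Put $\|h\|_{\cD_k}=\|\lr v^kh\|_\cD$, and let $\cD_k'$ be the dual of $\cD_k$ for the product of $L^2_k$. Fix a smooth partition $1=\sum_R\psi_R$, $R=1,2,4,\dots$, with $\psi_R$ supported in $S_R=\{R/2\le\lr v\le2R\}$ and $\lr v|\nabla\psi_R|\ls1$. Finally let
\[
a=s/2\ \text{ if }\ga>-2s,\qquad a=s\ \text{ if }\ga\le-2s .
\]

\begin{lem}\label{LD}
\begin{itemize}
\item[(i)] Multiplication by $\psi$ is bounded on $\cD$ if $|\psi|+\lr v|\nabla\psi|\ls1$. Moreover $\sum_R\|\psi_Rh\|_\cD^2\ls\|h\|_\cD^2$, and $\|\sum_Rh_R\|_\cD^2\ls\sum_R\|h_R\|^2_\cD$ if $\supp h_R\subset S_R$.
\item[(ii)] The translations $\tau_w$ are bounded on $\cD_k$, locally uniformly in $w$.
\item[(iii)] $L^2_k\cap H^s_{k+s+\ga/2}\subset\cD_k$.
\item[(iv)] If $\supp h\subset S_R$, $|w|\le1$ and $0\le\eta\le a$, then $\|\Delta_wh\|_2\ls(|w|R^\ka)^\eta\|h\|_\cD$.
\end{itemize}
\end{lem}

\begin{proof}
The $H^s$ parts of (i) are standard. For $E_0$, use \eqref{mult}, the bound $\sum_R|\psi_R(v')-\psi_R(v)|^2\ls\al^2$, and the fact that $|v'|\sim|v|$ when $u=0$.

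For (ii), note that $N_0(\tau_wH)=N_w(H)$, and apply \eqref{centre} and (i). For (iii), interpolate $\|\Lambda_0^{1/2}H\|_2\ls\|H\|_{H^1_1}$ with the identity on $L^2$, and use \eqref{sector}.

It suffices to prove (iv) for $\eta=a$, since $\|\Delta_wh\|_2\le2\|h\|_\cD$. By \eqref{mult} and \eqref{sector},
\[
\|h\|_{H^s}+\|\Lambda_0^{s/2}h\|_2\ls R^{-\ga/2}\|h\|_\cD .
\]
The $H^s$ bound settles the case $\ga\le-2s$, and also the case $R\le8$. Otherwise write $h=h_1+h_2$, where $h_1=\mathbf 1_{\{\Lambda_0\le K\}}h$ and $K=R/|w|$. By \eqref{fields}, $\||v|\nabla h_1\|_2\ls\|\Lambda_0h_1\|_2$. As $\Delta_wh$ is supported in $\{|v|\sim R\}$,
\[
\|\Delta_wh\|_2\ls\frac{|w|}R\|\Lambda_0h_1\|_2+\|h_2\|_2\ls K^{-s/2}\|\Lambda_0^{s/2}h\|_2\ls|w|^{s/2}R^{-(\ga+s)/2}\|h\|_\cD .
\]
Finally $-(\ga+s)/2\le\ka s/2$ by \eqref{kappa}.
\end{proof}

\subsection{Upper bound and coercivity}
Put $s_0=(s-\frac14)^+<s$ and
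\[
\cN_u(h)^2=\int|v-u|^\ga\Big(|h|^2+\int b\,|h'-h|^2d\sigma\Big)dv .
\]

\begin{lem}\label{Lform}
We have
\begin{equation}\label{pot}
\iint|g(u)||v-u|^\ga|h|^2dudv\ls\|g\|_{L^2_5}\|h\|^2_{H^{s_0}_{\ga/2}},\qquad\int|g(u)|\,\cN_u(h)^2du\ls\|g\|_{L^2_9}\|h\|_\cD^2 .
\end{equation}
\end{lem}

\begin{proof}
Let $H=\lr v^{\ga/2}h$. We have $|v-u|^\ga\ls\lr u^3\lr v^\ga(1+|v-u|^\ga\mathbf 1_{|v-u|\le1})$. Let $1/p=1/2+2s_0/3$. By {\bf(A3)}, $|\ga|<3/2+2s_0$, so $|\cdot|^\ga\in L^p(B_1)$. Young's inequality and the embedding $H^{s_0}\subset L^{6/(3-2s_0)}$ give the first bound.

For the second, only the term with $|h'-h|^2$ remains. On $\{|v-u|\ge1\}$ it is $\ls N_u(\lr{v-u}^{\ga/2}h)^2$, because the weight $\lr{v-u}^{\ga/2}$ changes by a relative amount $O(\al)$ from $v$ to $v'$. Apply \eqref{mult} with $\psi=(\lr{v-u}/\lr v)^{\ga/2}$, for which $|\psi|+|v-u||\nabla\psi|\ls\lr u^{5/2}$, and then \eqref{centre}. This bounds the term by $C\lr u^7\|h\|_\cD^2$, and $\|g\|_{L^1_7}\ls\|g\|_{L^2_9}$.

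On $\{|v-u|\le1\}$, put $O(v,r)=r^{-3}\int_{|y-v|\le r}|h(y)-h(v)|^2dy$. Insert $h(y)$ between $h'$ and $h$, and average over $y\in B(v,|v'-v|)$. This gives
\[
|h'-h|^2\ls O(v,2|v-u|\tan\al)+O(v',2|v'-u|\tan\al).
\]
By \eqref{cv}, the second term contributes no more than a multiple of the first. After integration in $\al$, the contribution of this region is
\[
\ls\int_{|v-u|\le1}|v-u|^{\ga+2s}\,\Gamma(v)\,dv,\qquad\Gamma(v)=\int_{|y-v|\le2}\frac{|h(y)-h(v)|^2}{|y-v|^{3+2s}}dy .
\]
Since $\ga+2s>-1$, we have $\int_{|u-v|\le1}|g(u)||v-u|^{\ga+2s}du\ls\lr v^\ga\|g\|_{L^2_3}$. Also $\int\lr v^\ga\Gamma\,dv\ls\|H\|_{H^s}^2$. The lemma follows.
\end{proof}

\begin{prop}\label{PQ}
Let $k\ge9$. Then
\begin{equation}\label{upper}
\|Q(g,h)\|_{\cD_k'}\ls\|g\|_{L^2_k}\|h\|_{\cD_k}.
\end{equation}
If $g\ge0$, $\int g\ge m_0>0$ and $\|g\|_{L^2_k}\le M$, there are $c,C>0$, depending on $B,k,m_0,M$, such that
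\begin{equation}\label{coer}
(Q(g,h),h)_{L^2_k}\le-c\|h\|_{\cD_k}^2+C\|h\|_{L^2_k}^2 .
\end{equation}
\end{prop}

\begin{proof}
By density we may take $h,\phi\in C_c^\infty$.

\step{Step 1: Upper bound without weight.} Let $(\varphi_j)_{j\in\mathbb Z}$ be a smooth partition of unity on the shells $|v-u|\sim2^j$. Let $\tilde\varphi_j$ be cutoffs on wider shells, such that $\varphi_jA_u\phi=\varphi_jA_u(\tilde\varphi_j\phi)$. Each of the families $a_j=2^{-j\ga/2}|v-u|^\ga\varphi_j$ and $\tilde a_j=2^{j\ga/2}\tilde\varphi_j$ satisfies
\[
\sum_j\big(|a_j(v)|^2+|a_j(v')|^2+\al^{-2}|a_j(v')-a_j(v)|^2\big)\ls|v-u|^\ga .
\]
By \eqref{sector},
\[
|(|\cdot-u|^\ga h,A_u\phi)|\ls\sum_jN_u(a_jh)N_u(\tilde a_j\phi)\ls\cN_u(h)\cN_u(\phi).
\]
Thus \eqref{rep} and \eqref{pot} give $|(Q(g,h),\phi)|\ls\|g\|_{L^2_9}\|h\|_\cD\|\phi\|_\cD$.

\step{Step 2: Coercivity without weight.} Let $H=\lr v^{\ga/2}h$. By \eqref{cv},
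\[
(Q(g,h),h)=-\frac12\int Bg_*(h'-h)^2+c_b\iint g(u)|v-u|^\ga h^2,\qquad c_b=\frac12\int\big((\cos\al)^{-3-\ga}-1\big)d\nu .
\]
Choose $r=r(m_0,M)$ so that $g_r=g\mathbf 1_{B_r}$ has mass at least $m_0/2$. For $|u|\le r$ we have $(H'-H)^2\ls|v-u|^\ga(h'-h)^2+\al^2H^2$. Hence
\[
\int g_r(u)N_u(H)^2du\ls\int Bg_*(h'-h)^2+\|H\|_2^2 .
\]
By Lemma \ref{LADVW}, the left side controls $\|H\|_{H^s}^2$. By \eqref{centre}, it then controls $N_0(H)^2$ as well. We bound the $c_b$ term by \eqref{pot} and use
\begin{equation}\label{interp}
\|h\|_{H^{s_0}_{\ga/2}}\le\epsilon\|h\|_\cD+C_\epsilon\|h\|_2 .
\end{equation}
This gives $(Q(g,h),h)\le-c\|h\|_\cD^2+C\|h\|_2^2$.

\step{Step 3: The commutator.} Let $W=\lr v^k$ and
\[
\mathcal C=(WQ(g,h)-Q(g,Wh),\phi)=\int Bg_*h\,\phi'\,(W'-W).
\]
Split $\mathcal C=\mathcal C_1+\mathcal C_2$, where $\mathcal C_1$ is the part with $|v-u|\sin\al\le\lr v/2$.

In that region $|W'-W|\ls\al\lr uW$, and $|P_{\al,u}W-W|\ls\al^2\lr u^2W$ by \eqref{taylor}. Write $\phi'=(\phi'-\phi)+\phi$. Use the first of these bounds for the first piece and the second for the other. The Cauchy--Schwarz inequality and \eqref{pot} give
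\[
|\mathcal C_1|\ls\|g\|_{L^2_9}\|Wh\|_{H^{s_0}_{\ga/2}}\|\phi\|_\cD .
\]
In the remaining region $|v-u|^\ga\ls1$ and $W+W'\ls(\al|v-u|)^k\ls\al^k(W+W_*)$. We apply the first inequality in \eqref{cv} to the term with $W$, and the second to the term with $W_*$. As $k-\frac32>2s$, we obtain
\[
|\mathcal C_2|\ls\big(\|g\|_1\|Wh\|_2+\|h\|_1\|Wg\|_2\big)\|\phi\|_2\ls\|g\|_{L^2_k}\|Wh\|_2\|\phi\|_2 .
\]
Now apply Steps 1 and 2 to $Wh$ and use \eqref{interp}. This proves \eqref{upper} and \eqref{coer}.
\end{proof}

\subsection{Hypo-elliptic estimate for the transport equation}
For a compact time interval $I$, set
\[
X_k(I)=L^\infty(I;L^2_xL^2_k)\cap L^2(I;L^2_x\cD_k),\qquad Y_k(I)=L^2(I;L^2_xL^2_k),\qquad Z_k(I)=L^2(I;L^2_x\cD'_k).
\]
Note that $X_k\subset Y_k\subset Z_k$. Put $\delta=a/(1+2a)$.

\begin{lem}\label{Lhypo}
Let $h\in X_k(I)$ and $G=\cT h\in Z_k(I)$. Then $h\in C(I;L^2_xL^2_k)$ and $\frac d{dt}\|h\|^2_{L^2_xL^2_k}=2(G,h)_{L^2_xL^2_k}$. Moreover, for $0<\eta\le\delta$ and $|z|\le1$,
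\[
\|\Delta_zh\|_{Y_{k-\ka\eta}(I)}\ls|z|^\eta\big(\|h\|_{X_k(I)}+\|G\|_{Z_k(I)}\big).
\]
\end{lem}

\begin{proof}
The weight commutes with $\cT$, and $|[\Delta_z,\lr v^k]h|\ls|z|\lr v^k|\tau_zh|$. So we may take $k=0$. If $h$ has finitely many Fourier modes in $x$ and compact support in $v$, the energy identity is the usual one for the triple $\cD\subset L^2\subset\cD'$. The general case follows by truncation, thanks to Lemma \ref{LD}(i).

Parts (i) and (iv) of Lemma \ref{LD} give the estimate for $z=(0,w)$. It remains to gain $\eta$ derivatives in $x$. Let $h_m,G_m$ be the Fourier coefficients in $x$, with $m\in2\pi\mathbb Z^3\setminus\{0\}$. Put $h_{m,R}=\psi_Rh_m$ and $G_{m,R}=\psi_RG_m$. Choose $w$ parallel to $m$ with
\[
|w|=(|m|R^{2a\ka})^{-1/(1+2a)}\le1 .
\]
The correlation $C(t)=(\tau_wh_{m,R},h_{m,R})$ satisfies
\[
C'+i(m\cdot w)C=(G_{m,R},\tau_{-w}h_{m,R})+(\tau_wh_{m,R},G_{m,R}),\qquad\operatorname{Re}C=\|h_{m,R}\|_2^2-\tfrac12\|\Delta_wh_{m,R}\|_2^2 .
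\]
Integrate over $I$ and use Lemma \ref{LD}(iv). We get
\[
\int_I\|h_{m,R}\|_2^2\,dt\ls\Big((|w|R^\ka)^{2a}+\frac1{|m||w|}\Big)b_{m,R}=2\Big(\frac{R^\ka}{|m|}\Big)^{2\delta}b_{m,R},
\]
where
\[
b_{m,R}=\sum_{t\in\partial I}\|h_{m,R}(t)\|_2^2+\int_I\Big(\|h_{m,R}\|_\cD^2+\sum_\pm|(G_m,\psi_R\tau_{\pm w}h_{m,R})|\Big)dt .
\]
The left side is also at most $b_{m,R}$, so $\delta$ may be replaced by $\eta$.

To sum in $R$, write $\sum_R|(G_m,\psi_R\tau_{\pm w}h_{m,R})|=(G_m,\sum_Rc_R\psi_R\tau_{\pm w}h_{m,R})$ with $|c_R|=1$. By Lemma \ref{LD}(i) and (ii), this is $\ls\|G_m\|_{\cD'}\|h_m\|_\cD$. Hence $\sum_{m,R}b_{m,R}\ls\|h\|_{X_0}^2+\|G\|_{Z_0}^2$. This bounds $|D_x|^\eta h$ in $Y_{-\ka\eta}(I)$ and ends the proof.
\end{proof}

\section{Proof of Theorem \ref{T1} and Corollary \ref{C1}: gain of Sobolev regularity}

Let $F$ be one of the spaces $X_k(I)$, $Y_k(I)$. For $\sigma>0$, we say that $f\in B^\sigma(F)$ if $f\in F$ and
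\[
\sup_{|z|\le1}|z|^{-\sigma}\|\Delta_z^Nf\|_F<\infty
\]
for an integer $N>\sigma$. Translations are bounded on $F$ by Lemma \ref{LD}(ii). So by Marchaud's inequality the choice of $N>\sigma$ does not matter. We also use two standard properties of these Nikol'skii spaces \cite{N}:
\begin{itemize}
\item $B^\sigma(X_k(I))\subset L^\infty(I;\cH^n_k)$ for $n<\sigma$;
\item $\nabla_x$ maps $B^\sigma(Y_k)$ into $B^{\sigma-1}(Y_k)$ for $\sigma>1$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{T1}]
Put $\ell_\sigma=\ell-s-\ka\sigma$. By Lemma \ref{LD}(iii), $f$ and its $x$-derivatives of order at most two lie in $X_{\ell_0}([0,T])$. In particular
\[
f\in L^\infty_{t,x}L^2_{\ell_0},\qquad \mathsf M(t):=\|f(t)\|_{L^\infty_x\cD_{\ell_0}}\in L^2(0,T).
\]
We shall prove that, whenever $\ell_\sigma\ge9$,
\begin{equation}\label{claim}
f\in B^\sigma\big(X_{\ell_\sigma}([t_1,T])\big)\qquad\text{for all }t_1>0,
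\end{equation}
and that $t_1=0$ is allowed if $f_0\in\cH^\sigma_\ell$. The theorem follows by taking $\sigma\in(n,n+1]$ with $\ka(\sigma-n)\le1-s$. Below, $9\le k\le\ell_0$ and $|z|\le1$.

\step{Step 1: The equation for the increments.} Let $h=\Delta_z^Nf$ with $z=(y,w)$. The operator $Q$ commutes with translations in $(x,v)$. The discrete Leibniz rule therefore gives
\begin{equation}\label{heq}
\cT h=Q(\tau_{Nz}f,h)+Q(h,f)+G_1+G_2,
\end{equation}
where
\[
G_1=\sum_{j=1}^{N-1}\binom NjQ\big(\tau_{(N-j)z}\Delta_z^jf,\Delta_z^{N-j}f\big),\qquad G_2=-N\,w\cdot\nabla_x\tau_z\Delta_z^{N-1}f .
\]
By \eqref{upper}, $\cT h\in Z_k([0,T])$, so Lemma \ref{Lhypo} applies. If $\sigma<N$ and $f\in B^\sigma(Y_k(I))$, then
\begin{equation}\label{G2}
\|G_2\|_{Y_k(I)}\ls|z|^\sigma .
\end{equation}
For $\sigma\le1$ this holds because $\nabla_xf\in Y_k$. For $\sigma>1$ it holds because $\nabla_xf\in B^{\sigma-1}(Y_k)$.

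\step{Step 2: Energy estimate.} Let $I=[t_1,T]$ and $N>\sigma$. Suppose that
\begin{equation}\label{input}
f\in B^\sigma(Y_k(I))\qquad\text{and}\qquad\|G_1\|_{Z_k(I)}\ls|z|^\sigma .
\end{equation}
Apply \eqref{coer} with $g=\tau_{Nz}f\ge0$, and apply \eqref{upper} to $Q(h,f)$. We find
\[
\frac d{dt}\|h\|^2_{L^2_xL^2_k}+c\|h\|^2_{L^2_x\cD_k}\ls(1+\mathsf M^2)\|h\|^2_{L^2_xL^2_k}+\|G_1\|^2_{L^2_x\cD_k'}+\|G_2\|^2_{L^2_xL^2_k}.
\]
Let $t_2>t_1$. By \eqref{input}, for each $z$ there is a time in $[t_1,t_2]$ at which $\|h\|_{L^2_xL^2_k}\ls|z|^\sigma$. Gronwall's lemma from that time on, together with \eqref{G2}, gives $f\in B^\sigma(X_k([t_2,T]))$. If $t_1=0$ and $f_0\in\cH^\sigma_\ell$, we start from time zero and take $t_2=0$.

\step{Step 3: The case $\sigma\le\delta$.} Lemma \ref{Lhypo}, applied to $f$ itself, gives $f\in B^\sigma(Y_{\ell_\sigma}([0,T]))$. Take $N=1$, so that $G_1=0$. Then Step 2 proves \eqref{claim}.

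\step{Step 4: Induction.} Suppose that \eqref{claim} holds on $I$ for some $\sigma\ge\delta$. Let $0<\eta\le\delta/4$ with $\ell_{\sigma+\eta}\ge9$. Take $N>2\sigma+2$ and $k=\ell_\sigma$. We have $\|\Delta_zf\|_{X_k}\ls|z|^\delta$. Agmon's inequality $\|\cdot\|_{L^\infty_x}\ls\|\cdot\|_{L^2_x}^{1/4}\|\cdot\|_{H^2_x}^{3/4}$ then yields, for every $j\ge1$,
\[
\|\Delta_z^jf\|_{L^\infty(I;L^\infty_xL^2_k)}+\|\Delta_z^jf\|_{L^2(I;L^\infty_x\cD_k)}\ls|z|^{\delta/4}.
\]
In each term of $G_1$, one of the orders $j$ and $N-j$ exceeds $\sigma$. We estimate that factor in $L^2_x$ by \eqref{claim}, and the other one in $L^\infty_x$. By \eqref{upper},
\[
\|G_1\|_{Z_k(I)}\ls|z|^{\sigma+\delta/4},
\]
and the same holds with $k$ replaced by $\ell_{\sigma+\eta}$.

With \eqref{heq} and \eqref{G2} we obtain $\|h\|_{X_k}+\|\cT h\|_{Z_k}\ls|z|^\sigma$. Lemma \ref{Lhypo} gives
\[
\|\Delta_z^{N+1}f\|_{Y_{\ell_{\sigma+\eta}}(I)}\ls|z|^{\sigma+\eta}.
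\]
So \eqref{input} holds with $\sigma+\eta$ and $\ell_{\sigma+\eta}$, and Step 2 proves \eqref{claim} for $\sigma+\eta$. Any admissible $\sigma$ is reached in finitely many steps. All constants depend only on the stated quantities.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
The negative assertion is contained in Theorem \ref{T3}. Let $-s\le\ga<0$, so that $\ka=0$ and $\ga+2s\in[0,2]$. By Lemma \ref{LIS}, if $q_0$ is large then in both cases $f(t)$ is bounded in $\cW^3_{12}$ for $t\ge t_1/2$. Thus $f$ is a strong solution of order $10$ there. Apply Theorem \ref{T1} on time intervals of length at most $t_1$.
\end{proof}

\section{Proof of Theorem \ref{T2}: finite smoothing effect}

In the next two sections $\ga+s<0$, so that $\ka>0$ and $|\ga+2s|<1$. We use the notation \eqref{packet}, with $R$ large. By \eqref{kappa},
\begin{equation}\label{small}
R^\ga(Rm+m^2)^s\ls R^{-\epsilon_0},\qquad\epsilon_0:=\min\{\tfrac12,s(\ka-\beta)\}>0 .
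\end{equation}

\begin{lem}\label{Lpacket}
Let $\phi=\chi_Re^{i\lambda v_1}$ with $|\lambda|\ls m$. For $|u|\le R/10$, the functions $A_u\phi$ and $k_\phi(u)$ are supported in $\{|v|\sim|v-u|\sim R\}$, and
\[
\||\cdot-u|^\ga A_u\phi\|_2\ls\lr u^{2s}R^{-\epsilon_0}V^{1/2},\qquad\|k_\phi(u)\|_1\ls\lr u^{2s}R^{-\epsilon_0}V .
\]
\end{lem}

\begin{proof}
On $\supp\chi_R$ we have $0.8R\le|v-u|\le1.3R$. The statement on supports follows, since $|v'-u|/|v-u|\in[2^{-1/2},1]$.

On $\supp\chi_R$ we also have $|v_1-u_1|\ls R+|u|$, and $|v_j-u_j|\le\varrho+|u|$ for $j=2,3$. Each $\partial_1$ applied to $\phi$ costs $O(m)$. Each $\partial_2$ or $\partial_3$ costs $O(1/\varrho)$, and $1/\varrho\le m$. As $\varrho m=R/\varrho=\sqrt{Rm}$, the second order terms of $\Delta_{\Sp}\phi$ are $O((\sqrt{Rm}+|u|m)^2)$. Its first order terms, and $\Omega_0\phi$, are $O(\lr uRm)$. Therefore
\[
[\phi]_u\ls\lr u^2(Rm+m^2)\mathbf 1_{\supp\chi_R},\qquad\big[|\cdot-u|^\ga\phi\big]_u\ls R^\ga[\phi]_u .
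\]
We conclude by \eqref{Lp} and \eqref{small}.
\end{proof}

\begin{lem}\label{Ltest}
For $\phi$ as above and $\ell\ge5$, we have $|(Q(f,f),\phi)|\ls R^{-\ell-\epsilon_0}V^{1/2}\|f\|_{L^2_\ell}^2$.
\end{lem}

\begin{proof}
Write $f=f_1+f_2$ with $f_1=f\mathbf 1_{|v|\le R/10}$. By \eqref{rep} and Lemma \ref{Lpacket},
\[
|(Q(f_1,f),\phi)|\ls\|f\|_{L^1_{2s}}\,R^{-\ell}\|f\|_{L^2_\ell}\,R^{-\epsilon_0}V^{1/2}.
\]
In $(Q(f_2,f_1),\phi)$ we have $\phi(v)=0$. Moreover $\phi(v')\ne0$ forces $|v-u|\sin\al\ge0.8R$, and hence $|u|\gtrsim R/\al$. The second inequality in \eqref{cv} gives
\[
|(Q(f_2,f_1),\phi)|\ls R^\ga\|f\|_1\|f\|_{L^2_\ell}V^{1/2}\int(R/\al)^{-\ell}\al^{-3/2}d\nu\ls R^{\ga-\ell}V^{1/2}\|f\|^2_{L^2_\ell}.
\]
Finally $\|\phi\|_{H^{2s}}\ls m^{2s}V^{1/2}$, so Lemma \ref{LHe} gives
\[
|(Q(f_2,f_2),\phi)|\ls R^{5/2-\ell}R^{\ga+2s-\ell}m^{2s}V^{1/2}\|f\|_{L^2_\ell}^2 .
\]
By \eqref{small}, both $R^\ga$ and $R^\ga m^{2s}$ are $\ls R^{-\epsilon_0}$. Also $5/2+2s-\ell<0$. The lemma follows.
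\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
\step{Step 1: Proof of (ii).} Choose a rational $\beta<\ka$ with $\ell'+\beta n>\ell$, where $n=\iota n_1+n_2$. Since $\cT\phi_R^\iota=0$, \eqref{weak} and Lemma \ref{Ltest} give
\[
\Big|\int f(t)\phi^\iota_R(t)\,dxdv-\int f_0\phi_R^\iota(0)\,dxdv\Big|\ls R^{-\ell-\epsilon_0}V^{1/2}.
\]
The packet has frequency $\iota m$ in $x_1$ and $m(1+\iota t)\sim m$ in $v_1$. Its envelope varies at scale $R$ in $v_1$, and at scale $\varrho\ge1/m$ in $v_2,v_3$. Hence its norm in $H_x^{-n_1}H^{-n_2}_{-\ell'}$ is $\ls m^{-n}R^{-\ell'}V^{1/2}$. If $f(t)\in H^{n_1}_xH^{n_2}_{\ell'}$, we deduce that
\[
V^{-1/2}\Big|\int f_0\phi_R^\iota(0)\,dxdv\Big|\ls R^{-\ell'-\beta n}+R^{-\ell-\epsilon_0}.
\]
This contradicts \eqref{typical} for small $\epsilon$.

\step{Step 2: Proof of (i).} Fix $\beta,\epsilon$ and an integer $M$. The data for which the supremum in \eqref{typical} is at most $M$ form a closed subset of the cone. To such a datum add
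\[
h_R=R^{-\ell-\epsilon/2}V^{-1/2}\big(\chi_R+\operatorname{Re}\phi_R^\iota(0)\big)\ge0 .
\]
Then $h_R\to0$ in $L^\infty_xL^2_\ell$, and in $H^2_xL^2_\ell$ if $\iota=0$. An integration by parts in $v_1$ gives
\[
\int h_R\phi_R^\iota(0)\,dxdv=R^{-\ell-\epsilon/2}V^{-1/2}\Big(\frac12\int\chi_R^2\,dv+o(V)\Big),\qquad\int\chi_R^2\,dv\sim V .
\]
So for large $R$ the new datum lies outside the closed set. That set is therefore nowhere dense, and Baire's theorem applies.
\end{proof}

\section{Proof of Theorem \ref{T3}: loss of local smoothness}

Put $\omega=\lr v^{\ga+2s}$, $\|h\|_*=\int|h|\,\omega\,dv$ and $q=12+3\ka$. We shall use that
\begin{equation}\label{conv}
\int|v-u|^\ga\lr v^{-4}dv\ls\lr u^\ga .
\end{equation}

\subsection{Stability in weighted $L^1$}

\begin{lem}\label{Lk}
We have $\|k_F(u)\|_*\ls\omega(u)\|F\|_{W^{2,\infty}_7}$. Consequently $\|Q(g,F)\|_*\ls\|g\|_*\|F\|_{W^{2,\infty}_7}$.
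\end{lem}

\begin{proof}
Normalize $F$ and put $H=|\cdot-u|^\ga F$. Then $[H]_u\ls|v-u|^\ga\lr u^2\lr v^{-5}$.

Let $\al\le1/\lr u$. The points $\tilde v$ in \eqref{second} then satisfy $\omega(v)\le\lr v\ls\lr{\tilde v}$. By \eqref{conv},
\[
\|P^*_{\al,u}H-H\|_*\ls\al^2\int\lr v[H]_u\,dv\ls\al^2\lr u^{\ga+2}.
\]
Let $\al\ge1/\lr u$. Then $\lr{v'}\ls\al\lr u\lr v$. With $p=(\ga+2s)^+$, this gives
\[
\|P^*_{\al,u}H-H\|_*\le\int|H|(P_{\al,u}\omega+\omega)\,dv\ls(\al\lr u)^p\lr u^\ga .
\]
Since $p<2s$, both ranges contribute $O(\lr u^{\ga+2s})$ after integration against $\nu$.
\end{proof}

\begin{lem}\label{Lstab}
Let $f^+,f^-,r\in L^\infty([0,T];\cW^3_q)$, with $f^+\ge0$ and with the norms of $f^\pm$ at most $M$. If $\cT r=Q(f^+,r)+Q(r,f^-)+G$, then
\[
\sup_{t\le T}\int\|r(t)\|_*\,dx\le C_{M,T}\Big(\int\|r(0)\|_*\,dx+\int_0^T\!\!\int\|G\|_*\,dxdt\Big).
\]
\end{lem}

\begin{proof}
On $[v,v']$ we have $\lr v\ls\lr u\lr{\tilde v}$. So \eqref{taylor} gives $|P_{\al,u}\omega-\omega|\ls\al^2\lr u^5\omega$. For the kernel with an angular cutoff, use $r\,(\omega'\operatorname{sgn}r'-\omega\operatorname{sgn}r)\le|r|(\omega'-\omega)$ and $f^+\ge0$. The proof of Lemma \ref{Lk} lets us remove the cutoff by dominated convergence. We obtain
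\[
\int Q(f^+,r)\,\omega\operatorname{sgn}r\,dv\le\iint f^+(u)|v-u|^\ga|r(v)|\,A_u\omega(v)\,dudv\ls M\|r\|_* .
\]
By Lemma \ref{Lk}, $\|Q(r,f^-)\|_*\ls M\|r\|_*$. Multiply the equation by $\omega\operatorname{sgn}r$, integrate, and apply Gronwall's lemma.
\end{proof}

\subsection{Propagation of a focusing packet}
Fix $t_0\in(0,T)$ and an amplitude $\varepsilon_R>0$. Define
\[
g^0=2\varepsilon_R\,\chi_R(v)\cos\big(m(x_1-(t-t_0)v_1)\big),\qquad\Sigma=\varepsilon_RR^{\ga+2s}V .
\]
Then $\cT g^0=0$ and $\|g^0\|_*\ls\Sigma$. At time $t_0$, the phase of $g^0$ does not depend on $v$.

\begin{prop}\label{Pfocus}
Let $f^\pm\ge0$ be solutions of \eqref{B}, with norms at most $M$ in $L^\infty([0,T];\cW^3_q)$, such that $f^+(0)-f^-(0)=g^0(0)$. Then, as $R\to\infty$ with $M,T,\beta$ fixed,
\[
\sup_{t\le T}\int\|f^+-f^--g^0\|_*\,dx=o(\Sigma).
\]
\end{prop}

\begin{proof}
The function $r=f^+-f^--g^0$ vanishes at $t=0$. It solves the equation of Lemma \ref{Lstab} with $G=Q(f^+,g^0)+Q(g^0,f^-)$. We estimate the two terms at fixed $(t,x)$.

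\step{Step 1: Estimate of $Q(f^+,g^0)$.} Use \eqref{rep}. By Lemma \ref{Lpacket}, the velocities $|u|\le R/10$ contribute $O(R^{-\epsilon_0}\Sigma)$. By Lemma \ref{Lk}, the others contribute
\[
\ls\varepsilon_Rm^2R^7\int_{|u|\ge R/10}\lr u^{1-q}du\ls\varepsilon_Rm^2R^{11-q}.
\]
Since $\Sigma\ge\varepsilon_RR/m$ and $m\ls R^\ka$, this is $O(R^{-2}\Sigma)$.

\step{Step 2: Estimate of $Q(g^0,f^-)$.} Let $\psi\in C_c^\infty(B_2)$ be equal to $1$ on $B_1$, and put $F=\psi(10v/R)f^-$. Then $\|f^--F\|_{W^{2,\infty}_7}\ls R^{-1}$. By Lemma \ref{Lk},
\[
\|Q(g^0,f^--F)\|_*\ls R^{-1}\Sigma,\qquad\|Q(g^0,F)\|_*\ls\Sigma .
\]
To improve the last bound, let $u\in\supp\chi_R$. Both $F$ and $k_F(u)$ are supported where $|v-u|\sim R$. The fields $\Omega_j$ commute with $A_u^*$, so
\[
\Omega_0k_F(u)=k_{\Omega_0F}(u)+\ga k_F(u),\qquad\Omega_jk_F(u)=k_{\Omega_jF}(u)\quad(j=1,2,3).
\]
As $\|\Omega_jF\|_{W^{2,\infty}_7}\ls R$, Lemma \ref{Lk} and \eqref{fields} give $\|\nabla_vk_F(u)\|_*\ls R^{\ga+2s}$. By translation invariance, $\partial_{u_1}k_F(u)=k_{\partial_1F}(u)-\partial_{v_1}k_F(u)$. Hence $\|\partial_{u_1}k_F(u)\|_*\ls R^{\ga+2s}$. One integration by parts in $u_1$ in $\int g^0(u)k_F(u)\,du$ now yields
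\[
\|Q(g^0,F)\|_*\ls\Sigma\min\Big\{1,\frac1{m|t-t_0|}\Big\}.
\]
The integral of this bound over $[0,T]$ is $O(\Sigma\,m^{-1}\ln m)=o(\Sigma)$. We conclude by Lemma \ref{Lstab}.
\end{proof}

\subsection{Transfer to bounded velocities}
Let $\zeta(v)=\psi(v/r_0)$, with $\psi$ as above and $0\le\psi\le1$. By \eqref{rep},
\begin{equation}\label{Kdef}
\big(Q(f^+,g)+Q(g,f^-),\zeta\big)=\int g(u)K(u)\,du,
\end{equation}
where $K=K_1+K_2$ and
\[
K_1(u)=\int f^+(v)|v-u|^\ga(A_v\zeta)(u)\,dv,\qquad K_2(u)=\int f^-(v)|v-u|^\ga(A_u\zeta)(v)\,dv .
\]

\begin{lem}\label{LK}
Suppose that $f^\pm\ge0$ have norms at most $M$ in $\cW^3_q$, that $\int f^-dv\ge1/2$, and that $\|f^--\mu\|_{L^\infty_xL^2_2}\le1$. There are $r_0,c>0$, depending only on $B$, such that
\[
|K|+|\nabla_xK|\le C_M\,\omega(u),\qquad K\le-cR^{\ga+2s}\ \text{ on }\supp\chi_R\ \text{ for }R\ge R_0(M,\beta).
\]
\end{lem}

\begin{proof}
The quantity $(A_v\zeta)(u)$ vanishes unless $u$ or one of its post-collisional velocities lies in $B_{2r_0}$. This forces $\lr u\ls\lr v$, and then $|(A_v\zeta)(u)|\ls\lr v^2$ by \eqref{taylor}. By \eqref{conv}, $|K_1|\ls\lr u^{6-q}$. Also $K_2=(k_{f^-}(u),\zeta)$, so $|K_2|\ls\omega(u)$ by Lemma \ref{Lk}. The same bounds hold with $\nabla_xf^\pm$ in place of $f^\pm$. This proves the first claim.

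Let $u\in\supp\chi_R$ and $R\ge100r_0$. If $|v|\le r_0$, then $\zeta(v)=1\ge\zeta(v')$, and $\zeta(v')=0$ once $|v-u|\sin\al\ge3r_0$. Therefore $A_u\zeta(v)\le-c_1(R/r_0)^{2s}$. If $|v|\le R/2$, then \eqref{taylor} gives $|P_{\al,u}\zeta-\zeta|\ls\min\{1,(\al R/r_0)^2\}$, so $|A_u\zeta(v)|\le C_1(R/r_0)^{2s}$. The constants $c_1,C_1$ do not depend on $r_0$. The velocities $|v|\ge R/2$ contribute $O(R^{6-q})$ to $K_2$. Altogether,
\[
K(u)\le R^{\ga+2s}r_0^{-2s}\Big(-c_2\int_{|v|\le r_0}f^-dv+C_2\int_{|v|>r_0}f^-dv\Big)+C_MR^{6-q}.
\]
The last integral is $O(r_0^{-1/2})$, uniformly in $f^-$. So the bracket is at most $-c_2/4$ for a suitable $r_0$.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{T3}]
\step{Step 1: Existence and finite regularity.} If $\epsilon_1$ is small, Lemma \ref{LCHJ} gives a global strong solution of order $\ell-8$ for each $f_0\in\cX$. It satisfies $\rho\ge1/2$ and $\|f-\mu\|_{L^\infty_xL^2_{40}}\le1$, and hence \eqref{hydro}. Theorem \ref{T1} with $n=k+4$ gives the stated $C^k$ regularity. Theorem \ref{T1} with $n=7$ and $t_1=0$ gives
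\[
f\in L^\infty([0,T];\cH^7_q)\subset L^\infty([0,T];\cW^3_q)\qquad\text{for all }T,
\]
because $\ell-9-7\ka\ge q$.

\step{Step 2: Reduction.} Let $k$ be the least integer with $k\ge10+(\ell+1)/\ka$. Let $I\subset(0,\infty)$ be a bounded open interval, $T=\sup I$, $U\subset\T^3$ a ball, and $M$ an integer. Let $\mathcal E(I,U,M)$ be the set of $f_0\in\cX$ whose solution has norm at most $M$ in $L^\infty([0,T];\cW^3_q)$ and satisfies
\begin{equation}\label{loc}
\sum_{j\le k}\|\partial_{x_1}^jf(t)\|_{L^\infty(U\times B_{2r_0})}\le M
\end{equation}
for all $t\in I$. By Lemma \ref{Lstab} and weak-$*$ lower semicontinuity, this set is closed. We prove below that it has empty interior.

Granting this, take $f_0$ outside the union of these sets over all $M$ and all rational $I$ and $U$. By Baire's theorem such data form a dense $G_\delta$. For fixed $U$ and $M$, the set of times at which \eqref{loc} holds is closed, since $f$ is continuous in time with values in $L^1$. It contains no interval, by Step 1 and the choice of $f_0$. The union of these countably many sets of times is thus meagre, and its complement is the required dense $G_\delta$.

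\step{Step 3: Two nearby data.} Suppose that $\mathcal E=\mathcal E(I,U,M)$ has an interior point $F_0$. Replacing it by $(1-\vartheta)F_0+\vartheta\mu$ with $\vartheta$ small, we may assume that $F_0\ge\vartheta\mu$ and $\|F_0-\mu\|_{\cH^8_\ell}<\epsilon_1$. Fix $t_0\in I$, and fix $\beta<\ka$ with $\beta(k-\frac{19}2)>\ell+1$. Set
\[
\varepsilon_R=\frac{R^{-\ell}m^{-8}V^{-1/2}}{\ln R},\qquad f_0^\pm=F_0+\varepsilon_R\chi_R(v)\big(1\pm\cos m(x_1+t_0v_1)\big)-c_R(v).
\]
Here $c_R$ has the same mass, momentum and energy as $\varepsilon_R\chi_R$, and it is taken in a fixed five-dimensional subspace of $C_c^\infty(B_1)$. Since $\varepsilon_RVR^2\to0$, we have $c_R\to0$ in $C^\infty$. The packet is $O(1/\ln R)$ in $\cH^8_\ell$, and its support leaves every compact set. Hence $f_0^\pm\in\cX$ for large $R$, and $f_0^\pm\to F_0$ in $\cX$. So $f_0^\pm\in\mathcal E$ for large $R$. Proposition \ref{Pfocus} and Lemma \ref{LK} apply to their solutions $f^\pm$.

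\step{Step 4: The contradiction.} Let $g=f^+-f^-$. Take a nonzero $\eta\in C_c^\infty(U)$ with $\eta\ge0$, and put
\[
J(t)=\int g\,\zeta(v)\,\eta(x)e^{-imx_1}dxdv,\qquad\mathcal S(t)=\int g(t,x,u)K(t,x,u)\,\eta(x)e^{-imx_1}dxdu .
\]
We have $\cT g=Q(f^+,g)+Q(g,f^-)$. So by \eqref{Kdef},
\[
J'=\mathcal S+\int g\,\zeta\,v\cdot\nabla_x(\eta e^{-imx_1})\,dxdv .
\]
Integrating by parts $k$ times in $x_1$ and using \eqref{loc}, we find
\begin{equation}\label{Jb}
|J|\ls m^{-k},\qquad|J'-\mathcal S|\ls m^{1-k}\qquad\text{on }I .
\end{equation}

Since $|K|\ls\omega$, Proposition \ref{Pfocus} allows us to replace $g$ by $g^0$ in $\mathcal S$, with an error $o(\Sigma)$. Expand the cosine in $g^0$. The term containing $e^{-2imx_1}$ is $O(\Sigma/m)$, by one integration by parts in $x_1$ and the bound on $\nabla_xK$. Hence, uniformly in $t$,
\[
\mathcal S(t)=\varepsilon_R\int\chi_R(u)K(t,x,u)\,\eta(x)e^{-im(t-t_0)u_1}dxdu+o(\Sigma).
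\]
For $|t-t_0|\le1/(2mR)$, the real part of the exponential is at least $1/2$ on $\supp\chi_R$. Lemma \ref{LK} then gives $\operatorname{Re}\mathcal S(t)\le-c\Sigma$ for large $R$. Integrating over this time interval and using \eqref{Jb}, we obtain
\[
\frac\Sigma{mR}\ls m^{-k}.
\]
But $V=R^2/m$, so $\Sigma=R^{1+\ga+2s-\ell}m^{-17/2}/\ln R$. The last inequality becomes
\[
m^{k-19/2}\ls R^{\ell-\ga-2s}\ln R .
\]
This is false for large $R$, because $m\sim R^\beta$ and $\beta(k-\frac{19}2)>\ell+1>\ell-\ga-2s$. Thus $\mathcal E$ has empty interior, and the proof is complete.
\end{proof}

\section{Appendix}

We record the quoted results in the form in which they were used.

\begin{lem}[\cite{ADVW}]\label{LADVW}
Let $g\ge0$ satisfy $\|g\|_1\ge m_0>0$ and $\|g\|_{L^1_2}+\int g\ln(1+g)\,dv\le M$. Then
\[
\|H\|_{H^s}^2\le C(b,m_0,M)\Big(\int b\,g_*(H'-H)^2\,d\sigma dv_*dv+\|H\|_2^2\Big).
\]
\end{lem}

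\begin{lem}[{\cite[Theorem 1.1]{He}}]\label{LHe}
If $|\ga+2s|<1$, then $|(Q(g,h),\phi)|\ls\|g\|_{L^2_{5/2}}\|h\|_{L^2_{\ga+2s}}\|\phi\|_{H^{2s}}$.
\end{lem}

This is the case $a=0$, $b=2s$, $w_1=\ga+2s$, $w_2=0$ of that theorem. The norms of $g$ that appear there are bounded by $\|g\|_{L^2_{5/2}}$.

\begin{lem}[{\cite[Theorem 1.1]{CHJ}}]\label{LCHJ}
Assume {\bf(A1)}--{\bf(A3)}. For each sufficiently small $\epsilon>0$ the following holds. Let $\ell\ge48$, and let $0\le f_0\in H^2_xL^2_\ell$ have the total mass, momentum and energy of $\mu$, with $\|f_0-\mu\|_{H^2_xL^2_{48}}<\epsilon$. Then \eqref{B} has a unique global solution $f\ge0$ with $\sup_t\|f(t)-\mu\|_{H^2_xL^2_{40}}\ls\epsilon$ and
\[
f-\mu\in L^\infty\big(\R^+;L^2_xL^2_\ell\cap H^2_xL^2_{\ell-8}\big)\cap L^2\big(\R^+;L^2_xH^s_{\ell+\ga/2}\cap H^2_xH^s_{\ell-8+\ga/2}\big).
\]
\end{lem}

\begin{lem}\label{LIS}
For all $n$ and $k$ there is a finite $q=q(n,k,B)$ with the following properties.
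\begin{itemize}
\item[(i)] {\rm(\cite[Theorem 1.2 and the remarks after it]{IS})} Let $\ga\le0$ and $\ga+2s\in[0,2]$. Consider a smooth, periodic, rapidly decaying solution in the sense of \cite[Definition 2.1]{IS} that satisfies \eqref{hydro}. Then $\sup_{t\ge t_1}\|f(t)\|_{\cW^n_k}$ is bounded in terms of $B,n,k,t_1$, the constants in \eqref{hydro} and $\|f_0\|_{\cW^0_q}$.
\item[(ii)] {\rm(\cite[Theorem 1.1]{HST})} Let $-3<\ga<0$, and let $f_0\ge0$ be bounded below by a positive constant on some ball of phase space, with $\lr v^qf_0$ bounded. Then there is a classical solution on some $[0,T]$ such that $\lr v^k$ times each derivative of $f$ of order at most $n$ is bounded, uniformly in $v$ and locally uniformly in $(t,x)\in(0,T]\times\R^3$.
\end{itemize}
\end{lem}

\end{document}
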